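\documentclass[11pt, reqno]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\End}{\operatorname{End}}
\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\Inv}{\operatorname{Inv}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\mm}{\mathfrak{m}}

\begin{document}

\title[Hadamard Matrices of Order 4 Modulo 8]{The Subfactors and Quantum Groups of Hadamard Matrices of Order 4 Modulo 8}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the standard invariant of the subfactor attached to any real Hadamard matrix of order $N\equiv 4 \pmod 8$ with $N>4$. It is always the Temperley--Lieb--Jones invariant: the principal graph is $A_\infty$ and the associated quantum permutation group is $S_N^+$. This covers the Hadamard matrix of order $12$ and all Paley matrices of the second type. The proof rests on a congruence for the correlation sums of the rows, and it also applies to several families of complex Hadamard matrices.
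\end{abstract}

\maketitle

\section{Introduction and Statement of Results}\label{sec_Intro}

Every Hadamard matrix gives rise to a subfactor of the hyperfinite $\mathrm{II}_1$ factor \cite{Po, JS} and to a quantum permutation group \cite{BBS}. Computing the invariants of these objects is a long-standing problem, even for the real Hadamard matrix of order $12$. Our purpose is to solve it for all real Hadamard matrices whose order is congruent to $4$ modulo $8$.

The problem can be phrased in terms of linear algebra. A \emph{complex Hadamard matrix} of order $N$ is an $N\times N$ matrix $H$ with entries of modulus one and $HH^*=NI$. It is \emph{real} if its entries are $\pm1$. We view its rows $h_1,\dotsc,h_N$ as invertible elements of the algebra $\mathbb{C}^N$, and we write $\tau(f):=\frac1N\sum_x f_x$ for $f\in\mathbb{C}^N$. Then $\tau(h_i/h_j)=\delta_{ij}$, and the orthogonal projection onto the line through $h_i/h_j$ is
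\begin{equation*}
P_{ij}(f):=\tau(f h_j/h_i)\; h_i/h_j .
\end{equation*}
The projections in any row or column of the array $(P_{ij})$ are mutually orthogonal and add up to the identity.

\begin{defi}\label{def_Fix}
For $k\geq 1$, let $\Fix_k(H)$ be the space of functions $\xi:\{1,\dotsc,N\}^k\to\mathbb{C}$ such that
\begin{equation}\label{for_Fix}
\sum_{j_1,\dotsc,j_k} \xi(j_1,\dotsc,j_k)\, P_{i_1j_1}\dotsm P_{i_kj_k}=\xi(i_1,\dotsc,i_k)\,\id
\end{equation}
for all $i_1,\dotsc,i_k$. We put $d_k(H):=\dim\Fix_k(H)$.
\end{defi}

\noindent These spaces make up the standard invariant of the subfactor. For $N\geq4$ we always have
\begin{equation*}
d_k(H)\geq C_k:=\frac{1}{k+1}\binom{2k}{k},
\end{equation*}
and equality for all $k$ means that the invariant is the Temperley--Lieb--Jones planar algebra. Jones \cite[\S 2.11]{J3} asked whether the numbers $d_k(H)$ can be computed efficiently, and whether some $H$ has $d_k(H)=C_k$ for all $k$. The system \eqref{for_Fix} has $N^k$ unknowns, so direct calculation reaches only small $k$. The two earlier results closest to ours are the following.

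\begin{theorem}[Jaeger, Matsumoto and Nomura \cite{JMN}]\label{thm_JMN}
If $H$ is a real Hadamard matrix of order $N\equiv4\pmod 8$ and $N>4$, then $d_2(H)=2$.
\end{theorem}

\begin{theorem}[Montgomery \cite{Mo}]\label{thm_Mo}
The Paley Hadamard matrices of the second type give subfactors of infinite depth.
\end{theorem}

Our main theorem extends the first of these to every $k$.

\begin{theorem}\label{thm_real}
If $H$ is a real Hadamard matrix of order $N\equiv4\pmod 8$ and $N>4$, then
\begin{equation*}
d_k(H)=\frac{1}{k+1}\binom{2k}{k}\qquad\text{for all } k\geq1.
\end{equation*}
Thus the subfactor of $H$ has principal graph $A_\infty$, and the quantum permutation group of $H$ is $S_N^+$.
\end{theorem}

\noindent Nothing is assumed about $H$ except its order. For a prime power $q$, Paley's matrices \cite{Pa} of the second type have order $2(q+1)$ with $q\equiv1\pmod4$. So Theorem \ref{thm_real} identifies the standard invariants of all the subfactors in Theorem \ref{thm_Mo}. It also applies to his matrices of the first type, of order $q+1$, when $q\equiv3\pmod 8$ and $q>3$.

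There is a companion statement for complex matrices. We write $J$ for the matrix whose entries are all $1$.

\begin{theorem}\label{thm_complex}
The conclusions of Theorem \ref{thm_real} hold for a complex Hadamard matrix $H$ of order $N\geq5$ in each of the following cases.
\begin{enumerate}
\item The entries of $H$ are fourth roots of unity and $N\equiv2\pmod4$.
\item The entries of $H$ are cube roots of unity and $9\nmid N$.
\item $H=(J+\theta S)/(1+\theta)$, where $\theta=\sqrt{-N}$ and $S$ is obtained from a real Hadamard matrix of order $N+1$ by deleting a row and a column which consist of ones.
\end{enumerate}
\end{theorem}

\noindent Case (2) includes Tao's matrix of order $6$ \cite{Ta}. For the matrices in case (3) see \cite{Sz}. They include the circulant matrices of prime order $p\equiv3\pmod4$, $p\geq7$, found by Bj\"orck \cite{Bj} and by Munemasa and Watatani \cite{MW}.

Both theorems come from a single estimate, which holds when $H$ is close to $J$ in a non-archimedean sense.

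\begin{defi}\label{def_adm}
A complex Hadamard matrix $H$ of order $N$ is \emph{admissible} if the field generated by its entries has a non-archimedean absolute value $|\cdot|_v$ such that
\begin{equation*}
|H_{ix}-1|_v^3<|N|_v\qquad\text{for all } i,x.
\end{equation*}
\end{defi}

\begin{theorem}\label{thm_bound}
If $H$ is admissible of order $N\geq3$, then $d_k(H)\leq4^k$ for all $k\geq1$.
\end{theorem}

\noindent For $N\geq5$ this estimate leaves only one possible principal graph.

\begin{cor}\label{cor_adm}
If $H$ is admissible of order $N\geq5$, then $d_k(H)=C_k$ for all $k\geq1$.
\end{cor}

Section \ref{sec_Rel} explains how Definition \ref{def_Fix} is related to subfactors and quantum groups, and compares our results with earlier work. Section \ref{sec_Prelim} contains the facts about tensors and graphs that we need. The results above are proved in Section \ref{sec_Proofs}, and Section \ref{sec_cr} describes the limits of the method.

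\section{Relationships with Subfactors and Quantum Permutation Groups}\label{sec_Rel}

Let $\Delta\subset M_N(\mathbb{C})$ be the algebra of diagonal matrices. If $H$ is a complex Hadamard matrix, then $\Delta$ and $H\Delta H^{-1}$ form a commuting square between $\mathbb{C}$ and $M_N(\mathbb{C})$ \cite{Po}. Iterating the basic construction produces an irreducible hyperfinite subfactor of index $N$ \cite{JS}. This is the \emph{Hadamard}, or \emph{spin model}, subfactor of $H$.

Wang's quantum permutation group $S_N^+$ \cite{Wa} is defined by the universal $C^*$-algebra generated by projections $u_{ij}$ which sum to $1$ along each row and column. The assignment $u_{ij}\mapsto P_{ij}$ is a representation of this algebra. The smallest quantum subgroup of $S_N^+$ through which it factors is denoted by $G_H$ \cite{BB, BBS}. We use the following known description of these objects. A connected account is given in \cite{Ba3}.

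\begin{theorem}[Jones \cite{J3}; Banica, Bichon and Schlenker \cite{Ba1, Ba2, BB, BBS}]\label{thm_dict}
Let $H$ be a complex Hadamard matrix of order $N\geq4$.
\begin{enumerate}
\item $\Fix_k(H)$ is the space of $G_H$-fixed vectors in $(\mathbb{C}^N)^{\otimes k}$. We have $d_k(H)\geq C_k$, with equality for all $k$ if and only if $G_H=S_N^+$.
\item The spaces $\Fix_k(H)$ form a subfactor planar algebra of index $N$, which is the standard invariant of the subfactor of $H$.
\end{enumerate}
\end{theorem}

\noindent Depending on conventions, $H$ may have to be transposed or conjugated in the last assertion. This has no effect on our results, since both operations preserve admissibility.

A subfactor planar algebra of index $N$ has a \emph{principal graph} \cite{GHJ, J3}. This is a connected, locally finite, rooted bipartite graph, possibly with multiple edges. Its adjacency matrix has a positive eigenvector with eigenvalue $\sqrt N$, which need not be square summable. In the situation of Theorem \ref{thm_dict}, $d_k(H)$ is the number of closed walks of length $2k$ at the root. The subfactor has finite depth if the graph is finite. The equalities $d_k(H)=C_k$ hold for all $k$ exactly when the graph is the half-line $A_\infty$, rooted at its end.

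The invariants were previously understood mainly for matrices built from groups. The Fourier matrix of a finite abelian group $A$ has $G_H\cong A$ and $d_k(H)=|A|^{k-1}$. Twisted tensor products of Fourier matrices were treated by Burstein \cite{Bu} and by Banica and Bichon \cite{BB2}. All such products have $d_2(H)>2$, so the matrices considered here are not among them. Theorem \ref{thm_JMN} was proved in the language of the Nomura algebra of $H$, whose dimension is $d_2(H)$. Theorem \ref{thm_Mo} was obtained from the spectrum of Jones's angle operator, by a method which does not determine the graph.

A representation which factors through no proper quantum subgroup is called \emph{inner faithful}. Brannan, Chirvasitu and Freslon \cite{BCF} obtained inner faithful matrix models for $S_N^+$ from topological generation results. Our theorems give explicit ones coming from Hadamard matrices, and in the real case the $P_{ij}$ have rational entries.

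\section{Preliminaries}\label{sec_Prelim}

Throughout this section $\kappa$ is a field of arbitrary characteristic, and vector spaces are finite dimensional.

Fix a $\kappa$-vector space $V$. By a \emph{$V$-space} we mean a vector space $X$ together with a linear map $\Phi:X\to\End(V)\otimes X$. We call it \emph{trivial} if $\Phi(x)=\id\otimes x$ for all $x$. If $X$ and $Y$ are $V$-spaces, with $\Phi(x)=\sum_r A_r\otimes x_r$ and $\Phi(y)=\sum_s A'_s\otimes y_s$, then $X\otimes Y$ is a $V$-space under
\begin{equation*}
\Phi(x\otimes y):=\sum_{r,s}A_rA'_s\otimes x_r\otimes y_s .
\end{equation*}
We take $X^{\otimes0}$ to be the trivial $V$-space $\kappa$. A subspace $Y\subset X$ is \emph{stable} if $\Phi(Y)\subset\End(V)\otimes Y$. In that case $Y$ and $X/Y$ are $V$-spaces. The space of \emph{invariant functionals} on $X$ is
\begin{equation*}
\Inv(X):=\{\xi\in X^*: (\id\otimes\xi)\Phi(x)=\xi(x)\id_V \text{ for all } x\in X\}.
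\end{equation*}
When $V$ has a non-degenerate symmetric bilinear form $B$, the map $\Phi$ is determined by its coefficients
\begin{equation*}
\Phi_{a,b}(x):=\sum_r B(a,A_rb)\,x_r\in X \qquad (a,b\in V).
\end{equation*}

\begin{prop}\label{prop_filt}
Let $W$ be a $V$-space with stable subspaces $W_1\subset W_2$ such that $W_1$ and $W/W_2$ are trivial and one-dimensional. Put $E:=W_2/W_1$. Then
\begin{equation*}
\dim\Inv(W^{\otimes k})\leq\sum_{m=0}^k\binom km 2^{k-m}\dim\Inv(E^{\otimes m}).
\end{equation*}
\end{prop}

\begin{proof}
If $Y\subset X$ is stable, restriction maps $\Inv(X)$ to $\Inv(Y)$ with kernel $\Inv(X/Y)$. Hence
\begin{equation*}
\dim\Inv(X)\leq\dim\Inv(Y)+\dim\Inv(X/Y).
\end{equation*}
A stable subspace remains stable after tensoring on either side with a $V$-space. We may therefore apply this inequality in each factor of $W^{\otimes k}$. We obtain a sum over the $3^k$ tensor products whose factors are $W_1$, $E$ or $W/W_2$. Trivial one-dimensional factors can be deleted, and exactly $\binom km2^{k-m}$ of the products have $m$ factors $E$.
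\end{proof}

Now let $E$ be a $\kappa$-vector space with a non-degenerate symmetric bilinear form $(\,,)$, and suppose that
\begin{equation}\label{for_dim}
\dim E=-2\quad\text{in }\kappa.
\end{equation}
Let $\Omega:=\sum_r f_r\otimes f_r^*$, where $(f_r)$ and $(f_r^*)$ are dual bases of $E$. Define $U\in\End(E\otimes E)$ by $U(x\otimes y):=(x,y)\Omega$, and let $U_i$ be $U$ acting on the factors $i$ and $i+1$ of $E^{\otimes n}$. We write $s_i$ for the transposition $(i,i+1)\in S_n$. The next proposition is a standard property of the Temperley--Lieb algebra. We include the proof because we need it in positive characteristic.

\begin{prop}\label{prop_TL}
The assignment $s_i\mapsto1+U_i$ defines an action of $S_n$ on $E^{\otimes n}$. If an element of $\mathbb{Z}[S_n]$ acts as zero on $(\mathbb{Q}^2)^{\otimes n}$, where $S_n$ permutes the factors, then it acts as zero on $E^{\otimes n}$.
\end{prop}

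\begin{proof}
Let $T_n$ be the ring with generators $t_1,\dotsc,t_{n-1}$ and relations
\begin{equation}\label{for_TL}
t_i^2=-2t_i,\qquad t_it_{i\pm1}t_i=t_i,\qquad t_it_j=t_jt_i\quad(|i-j|>1).
\end{equation}
In $T_n$ we have $(1+t_i)^2=1$. For $|i-j|=1$ we also have
\begin{equation*}
(1+t_i)(1+t_j)(1+t_i)=1+t_i+t_j+t_it_j+t_jt_i,
\end{equation*}
which is symmetric in $i$ and $j$. So $s_i\mapsto1+t_i$ defines a surjection $\mathbb{Z}[S_n]\to T_n$.

The operators $U_i$ satisfy \eqref{for_TL}. The first relation follows from \eqref{for_dim}, the second from $U_2(\Omega\otimes z)=z\otimes\Omega$ and $U_1(z\otimes\Omega)=\Omega\otimes z$, and the third is clear. This gives the action on $E^{\otimes n}$ and shows that it factors through $T_n$.

The operators $s_i-1$ on $(\mathbb{Q}^2)^{\otimes n}$ also satisfy \eqref{for_TL}, where the second relation expresses $\bigwedge^3\mathbb{Q}^2=0$. By Schur--Weyl duality the image of $T_n$ spans the commutant of $\mathrm{SL}_2$ on $(\mathbb{Q}^2)^{\otimes n}$, which has dimension $C_n$. On the other hand, $T_n$ is spanned over $\mathbb{Z}$ by the $C_n$ reduced words of Jones \cite[\S4.1]{J1}. The images of these words are therefore linearly independent, so $T_n$ acts faithfully on $(\mathbb{Q}^2)^{\otimes n}$. The second assertion follows.
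\end{proof}

We use this action to bound a space of invariants. Bounding a dimension by the vanishing of an antisymmetrizer is a familiar device in symmetric tensor categories (see \cite{DR}).

\begin{prop}\label{prop_key}
Assume \eqref{for_dim}, and make $E$ an $E$-space by the map $\Psi:E\to\End(E)\otimes E$ with coefficients
\begin{equation}\label{for_Psi}
\Psi_{\alpha,\beta}(\ell)=-(\alpha,\ell)\,\beta-(\ell,\beta)\,\alpha .
\end{equation}
Then $\dim\Inv(E^{\otimes m})\leq2^m$ for all $m\geq0$.
\end{prop}

\begin{proof}
We may assume $m\geq1$. Writing $\Psi(\ell)=\sum_r A_r\otimes\ell_r$, define $R\in\End(E\otimes E)$ by
\begin{equation*}
R(\ell\otimes\beta):=\sum_r A_r\beta\otimes\ell_r.
\end{equation*}
Pairing the first factor with $\alpha$ gives $\Psi_{\alpha,\beta}(\ell)$. So \eqref{for_Psi} says that $R(\ell\otimes\beta)=-\ell\otimes\beta-(\ell,\beta)\Omega$, that is, $R=-(1+U)$. Thus $R_i$ is the action of $-s_i$ in Proposition \ref{prop_TL}.

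If $x\in E^{\otimes m}$ and $\Psi(x)=\sum_r A_r\otimes x_r$, then the definition of the tensor product gives $R_1R_2\dotsm R_m(x\otimes\beta)=\sum_r A_r\beta\otimes x_r$. Hence every $\xi\in\Inv(E^{\otimes m})$ satisfies
\begin{equation}\label{for_pass}
(\id_E\otimes\xi)\circ R_1R_2\dotsm R_m=\xi\otimes\id_E .
\end{equation}

On $E^{\otimes2m}$ put $c_j:=R_jR_{j+1}\dotsm R_{j+m-1}$ for $1\leq j\leq m$, and $\xi^{(j)}:=\id_E^{\otimes j}\otimes\,\xi\otimes\id_E^{\otimes(m-j)}$ for $0\leq j\leq m$. By \eqref{for_pass} we have $\xi^{(j)}\circ c_j=\xi^{(j-1)}$, and so
\begin{equation*}
\xi^{(m)}\circ c_m\dotsm c_1=\xi^{(0)}.
\end{equation*}
The product $c_m\dotsm c_1$ has $m^2$ factors $R_i$. It is the action of $(-1)^m w$, where $w\in S_{2m}$ exchanges the two blocks of length $m$. Composing with any $\eta\in(E^{\otimes m})^*$, we find
\begin{equation}\label{for_swap}
(\eta\otimes\xi)\circ w=(-1)^m\,\xi\otimes\eta .
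\end{equation}

Suppose that $\xi_1,\dotsc,\xi_r\in\Inv(E^{\otimes m})$ are linearly independent and $r>2^m$. Embed $S_r$ in $S_{mr}$ as the group permuting $r$ blocks of length $m$, and put $a:=\sum_{\pi\in S_r}\sgn(\pi)\pi$. Since $\bigwedge^r\bigl((\mathbb{Q}^2)^{\otimes m}\bigr)=0$, the element $a$ acts as zero on $(\mathbb{Q}^2)^{\otimes mr}$. By Proposition \ref{prop_TL} it acts as zero on $E^{\otimes mr}$. Writing each $\pi$ as a product of exchanges of adjacent blocks and using \eqref{for_swap}, we get
\begin{equation*}
0=(\xi_1\otimes\dotsm\otimes\xi_r)\circ a=\sum_{\pi\in S_r}\sgn(\pi)^{m+1}\,\xi_{\pi(1)}\otimes\dotsm\otimes\xi_{\pi(r)} .
\end{equation*}
The $r!$ tensors on the right are linearly independent and their coefficients are $\pm1$. This is a contradiction in every characteristic.
\end{proof}

The last preliminary is a case of the classification of graphs of norm at most $2$ (see \cite[\S1.4]{GHJ}).

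\begin{prop}\label{prop_graph}
Let $\Gamma$ be a connected, locally finite, rooted bipartite graph which has a positive eigenvector with eigenvalue greater than $2$. Let $d_k$ be the number of closed walks of length $2k$ at the root. If $d_1=1$, $d_2=2$ and $d_k\leq4^k$ for all $k$, then $\Gamma$ is $A_\infty$, rooted at its end.
\end{prop}

\begin{proof}
Let $\Gamma'$ be a finite connected subgraph containing the root, with largest eigenvalue $\lambda$. Its Perron--Frobenius eigenvector is non-zero at the root, so $d_k\geq c\lambda^{2k}$ for some $c>0$. Hence $\lambda\leq2$. It follows that $\Gamma$ is infinite, since a positive eigenvector of a finite graph belongs to its largest eigenvalue.

Every finite connected subgraph of $\Gamma$ is therefore properly contained in some $\Gamma'$ as above. So its largest eigenvalue is strictly less than $2$, and $\Gamma$ contains no extended Dynkin diagram. The absence of $\tilde A_n$ for $n\geq1$ shows that $\Gamma$ is a tree with simple edges. The absence of $\tilde D_n$ for $n\geq4$ shows that it has at most one branch vertex, and that such a vertex has degree $3$.

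As $d_1=1$, the root is a leaf, and as $d_2=2$, its neighbour has degree $2$. If there were a branch vertex, then the arm ending at the root would have at least two edges and another arm would be infinite. Then $\Gamma$ would contain $\tilde E_8$, whose arms have $1$, $2$ and $5$ edges. So there is no branch vertex.
\end{proof}

\section{Proofs}\label{sec_Proofs}

Most of the work lies in Theorem \ref{thm_bound}. The coefficients of \eqref{for_Fix} are products of correlation sums of the rows of $H$. These sums vary with $H$, but we will see that their residues do not. The reduced system can then be handled by Propositions \ref{prop_filt} and \ref{prop_key}.

Let $H$ be admissible of order $N\geq3$, and let $K$ be the field generated by its entries. Let $\mathcal{O}\subset K$ be the valuation ring of $|\cdot|_v$, with maximal ideal $\mm$ and residue field $\kappa$. We write $e_1,\dotsc,e_N$ for the standard basis and $(\,,)$ for the standard bilinear form, over $\mathbb{Z}$ or $\kappa$. Put
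\begin{equation*}
\Lambda:=\Bigl\{\gamma\in\mathbb{Z}^N:\sum_i\gamma_i=0\Bigr\}.
\end{equation*}
For $\gamma\in\Lambda$ define
\begin{equation*}
Q(\gamma):=\tfrac12(\gamma,\gamma)\in\mathbb{Z},\qquad h^\gamma:=\prod_i h_i^{\gamma_i},\qquad \varphi(\gamma):=\tau(h^\gamma)\in K.
\end{equation*}
Thus $\varphi(e_i-e_j)=\delta_{ij}$. For real matrices the following congruence contains the classical fact that the product of four distinct rows has sum congruent to $N$ modulo $8$ (see \cite{CMW}).

\begin{prop}\label{prop_cong}
We have $N=0$ in $\kappa$. For every $\gamma\in\Lambda$ we have $\varphi(\gamma)\in\mathcal{O}$ and
\begin{equation*}
\varphi(\gamma)\equiv1-Q(\gamma)\pmod{\mm}.
\end{equation*}
\end{prop}

\begin{proof}
Let $\rho:=\max_{i,x}|H_{ix}-1|_v$, so that $\rho^3<|N|_v\leq1$. The elements $z\in K$ with $|z-1|_v\leq\rho$ form a multiplicative group, which contains every coordinate of every $h^\gamma$. Since $N=\sum_x(1-H_{1x}/H_{2x})$, we get $|N|_v\leq\rho<1$.

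Consider the symmetric function
\begin{equation*}
b(\gamma,\gamma'):=\tau\bigl((h^\gamma-1)(h^{\gamma'}-1)\bigr)=\varphi(\gamma+\gamma')-\varphi(\gamma)-\varphi(\gamma')+1 .
\end{equation*}
It satisfies
\begin{equation*}
b(\gamma+\gamma'',\gamma')-b(\gamma,\gamma')-b(\gamma'',\gamma')=\tau\bigl((h^\gamma-1)(h^{\gamma''}-1)(h^{\gamma'}-1)\bigr).
\end{equation*}
The right side has absolute value at most $\rho^3/|N|_v<1$. So $b$ is biadditive as a map to the additive group $K/\mm$. For $i,j<N$,
\begin{equation*}
b(e_i-e_N,e_N-e_j)=\delta_{ij}+1=-(e_i-e_N,e_N-e_j).
\end{equation*}
The vectors $e_i-e_N$ generate $\Lambda$, so $b(\gamma,\gamma')+(\gamma,\gamma')\in\mm$ for all $\gamma,\gamma'\in\Lambda$. This says that $\gamma\mapsto\varphi(\gamma)-1+Q(\gamma)$ is an additive map $\Lambda\to K/\mm$. It vanishes on the generators $e_i-e_N$, and hence everywhere.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_bound}]
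We first reduce \eqref{for_Fix} modulo $\mm$. Put $x_t:=e_{i_t}-e_{j_t}$, so that $P_{i_tj_t}(h^\gamma)=\varphi(\gamma-x_t)h^{x_t}$. Given $\gamma,\gamma'\in\Lambda$, apply \eqref{for_Fix} to $h^{\gamma'}$, multiply by $h^{-\gamma}$, and take $\tau$. We see that every $\xi\in\Fix_k(H)$ satisfies
\begin{multline}\label{for_scalar}
\sum_{j_1,\dotsc,j_k}\varphi(x_1-\gamma)\varphi(x_2-x_1)\dotsm\varphi(x_k-x_{k-1})\varphi(\gamma'-x_k)\,\xi(j_1,\dotsc,j_k)\\
=\varphi(\gamma'-\gamma)\,\xi(i_1,\dotsc,i_k)
\end{multline}
for all $\gamma,\gamma'$ and $i_1,\dotsc,i_k$. By Proposition \ref{prop_cong} this homogeneous linear system has coefficients in $\mathcal{O}$. A minor which is non-zero modulo $\mm$ is non-zero in $\mathbb{C}$. So $d_k(H)$ is at most the dimension over $\kappa$ of the space of solutions of the reduced system.

Next we write the reduced system in terms of $V$-spaces. Let $W:=\kappa^N$ and $\one:=\sum_ie_i$, and put
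\begin{equation*}
W_1:=\kappa\one,\qquad W_2:=\one^\perp,\qquad E:=W_2/W_1.
\end{equation*}
Here $W_1\subset W_2$ because $N=0$ in $\kappa$. The standard form induces a non-degenerate form on $E$, and $\dim E=N-2$. Thus \eqref{for_dim} holds.

Let $V:=\kappa^2\oplus E$, with the non-degenerate symmetric form
\begin{equation*}
B\bigl((s,t,\alpha),(s',t',\beta)\bigr):=ss'-st'-ts'+(\alpha,\beta).
\end{equation*}
For $\gamma\in\Lambda$ let $\bar\gamma$ be its image in $E$, and put $v_\gamma:=(1,Q(\gamma),\bar\gamma)\in V$. Then
\begin{equation*}
B(v_\gamma,v_{\gamma'})=1-Q(\gamma)-Q(\gamma')+(\gamma,\gamma')=1-Q(\gamma'-\gamma),
\end{equation*}
which is the residue of $\varphi(\gamma'-\gamma)$.

The vectors $v_\gamma$ span $V$. Indeed, $v_0=(1,0,0)$, and for $\gamma=e_1-e_2$ and $\gamma'=e_1-e_3$ we have $v_{\gamma+\gamma'}-v_\gamma-v_{\gamma'}+v_0=(0,1,0)$. Moreover the $\bar\gamma$ span $E$.

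Write $v_{ij}$ for $v_{e_i-e_j}$, and define $p_{ij}\in\End(V)$ by $p_{ij}(a):=B(v_{ij},a)v_{ij}$. The reduction of \eqref{for_scalar} is
\begin{equation*}
\sum_{j_1,\dotsc,j_k}\xi(j_1,\dotsc,j_k)\,B(v_\gamma,p_{i_1j_1}\dotsm p_{i_kj_k}v_{\gamma'})=\xi(i_1,\dotsc,i_k)\,B(v_\gamma,v_{\gamma'}).
\end{equation*}
Make $W$ a $V$-space by $\Phi(e_i):=\sum_jp_{ij}\otimes e_j$, and regard $\xi$ as a functional on $W^{\otimes k}$. Since the $v_\gamma$ span $V$ and $B$ is non-degenerate, the reduced system says exactly that $\xi$ is invariant. Therefore
\begin{equation}\label{for_red}
d_k(H)\leq\dim_\kappa\Inv(W^{\otimes k}).
\end{equation}

It remains to compute $\Phi$. Let $a=(s,t,\alpha)$ and $a'=(s',t',\beta)$, and choose representatives of $\alpha$ and $\beta$ in $W_2$. As $Q(e_i-e_j)=1-\delta_{ij}$, we have
\begin{equation*}
B(a,v_{ij})=s\delta_{ij}-t+\alpha_i-\alpha_j.
\end{equation*}
Put $\sigma:=ss'-st'-ts'$. Expanding $\Phi_{a,a'}(e_i)=\sum_jB(a,v_{ij})B(a',v_{ij})e_j$ gives
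\begin{multline}\label{for_Phi}
\Phi_{a,a'}(e_i)=\sigma e_i+(\alpha_i-t)(\beta_i-t')\one\\
-(\alpha_i-t)\beta-(\beta_i-t')\alpha+\sum_j\alpha_j\beta_je_j .
\end{multline}
We draw three conclusions, using $N=0$ and $\sum_i\alpha_i=\sum_i\beta_i=0$.

First, the sum of \eqref{for_Phi} over $i$ is $\bigl(\sigma+(\alpha,\beta)\bigr)\one=B(a,a')\one$. So $W_1$ is stable and trivial.

Second, the coordinates of \eqref{for_Phi} add up to $\sigma+(\alpha,\beta)=B(a,a')$ for every $i$. So $W_2$ is stable and $W/W_2$ is trivial.

Third, if $\ell=\sum_i\ell_ie_i$ with $\sum_i\ell_i=0$, then
\begin{equation}\label{for_PhiE}
\Phi_{a,a'}(\ell)\equiv\sigma\ell-(\alpha,\ell)\beta-(\ell,\beta)\alpha\pmod{W_1}.
\end{equation}

The right side of \eqref{for_PhiE} vanishes when one of $a,a'$ lies in $\kappa^2$ and the other lies in $E$. These two summands of $V$ are orthogonal, so the map induced by $\Phi$ on $E$ takes values in $\bigl(\End(\kappa^2)\oplus\End(E)\bigr)\otimes E$. Its second component is the map $\Psi$ of \eqref{for_Psi}. Projection onto $\End(E)$ is a homomorphism of unital algebras, so a functional on $E^{\otimes m}$ which is invariant for $\Phi$ is also invariant for $\Psi$. By Proposition \ref{prop_key} such functionals form a space of dimension at most $2^m$. Now \eqref{for_red} and Proposition \ref{prop_filt} give
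\begin{equation*}
d_k(H)\leq\sum_{m=0}^k\binom km2^{k-m}\,2^m=4^k.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_adm}]
Multiplying \eqref{for_Fix} for $k=1$ by $P_{i_1j}\neq0$ gives $\xi(j)=\xi(i_1)$ for all $j$. So $d_1(H)=1$.

Let $\xi\in\Fix_2(H)$. Take \eqref{for_Fix} with indices $(i,i')$, and multiply it on the left by $P_{ij}$ and on the right by $P_{i'j'}$. This gives
\begin{equation*}
\bigl(\xi(j,j')-\xi(i,i')\bigr)P_{ij}P_{i'j'}=0.
\end{equation*}
With $i=i'$ and $j=j'$ we see that $\xi$ is constant on the diagonal. If $i,i',j,j'$ are distinct, then Proposition \ref{prop_cong} gives
\begin{equation*}
\varphi(e_{i'}-e_{j'}-e_i+e_j)\equiv-1\pmod{\mm},
\end{equation*}
so $P_{ij}P_{i'j'}\neq0$ and $\xi(i,i')=\xi(j,j')$. In particular $\xi(i,i')=\xi(j,j')=\xi(i',i)$. For $N\geq5$, any two $2$-element subsets of $\{1,\dotsc,N\}$ are either disjoint or both disjoint from a third. Hence $\xi$ is constant off the diagonal. So $d_2(H)\leq2$, and equality holds by Theorem \ref{thm_dict}.

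By Theorem \ref{thm_bound}, and because $\sqrt N>2$, the principal graph satisfies the hypotheses of Proposition \ref{prop_graph}. It is therefore $A_\infty$, rooted at its end, and $d_k(H)=C_k$ for all $k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_real}]
For the $2$-adic absolute value we have $|H_{ix}-1|_2^3\leq\frac18$ and $|N|_2=\frac14$. So $H$ is admissible, and we apply Corollary \ref{cor_adm} and Theorem \ref{thm_dict}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_complex}]
It is again enough to check that $H$ is admissible.

In case (1), let $v$ extend the $2$-adic absolute value. Every fourth root of unity $\zeta$ has $|\zeta-1|_v^3\leq2^{-3/2}$, while $|N|_v=2^{-1}$.

In case (2), let $v$ extend the $3$-adic absolute value. Every cube root of unity $\zeta$ has $|\zeta-1|_v^3\leq3^{-3/2}$, while $|N|_v\geq3^{-1}$.

In case (3) we have $SJ=-J$ and $SS^T=(N+1)I-J$. Hence $(J+\theta S)(J-\theta S^T)=N(N+1)I$, so $H$ is a complex Hadamard matrix with entries $1$ and $z=(1-\theta)/(1+\theta)$. Let $v$ lie above a prime dividing the odd number $N$. Then $|\theta|_v=|N|_v^{1/2}<1$ and $|1+\theta|_v=1$. Since $z-1=-2\theta/(1+\theta)$, we get $|z-1|_v^3=|N|_v^{3/2}<|N|_v$.
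\end{proof}

\section{Concluding Remarks}\label{sec_cr}

The operator $R=-(1+U)$ in the proof of Proposition \ref{prop_key} is a specialization of the crossing in Kauffman's bracket \cite{Ka}. Its appearance can be explained by the Potts spin model \cite{J2}. This is the matrix $J+(t-1)I$ with $t+t^{-1}=2-N$. For $N\geq5$ its entries are not all of modulus one, but its rows still satisfy $\tau(h_i/h_j)=\delta_{ij}$. Since $(t-1)^2=-Nt$, it satisfies the inequality of Definition \ref{def_adm} at every prime dividing $N$. So Proposition \ref{prop_cong} shows that the correlation sums of an admissible matrix have the same residues as those of the Potts model.

The strict inequality in Definition \ref{def_adm} is needed. The real Hadamard matrix of order $8$ gives equality there, and it has $d_k(H)=8^{k-1}$, which exceeds $4^k$ for $k\geq4$. When $8\mid N$ the function $b$ in Proposition \ref{prop_cong} need not be biadditive modulo $\mm$, and our argument does not apply. In particular we have not determined the invariants of the Paley matrices of order $q+1$ with $q\equiv7\pmod8$ and $q>7$.

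Finally, Theorem \ref{thm_real} shows that the standard invariant cannot distinguish two real Hadamard matrices of the same order $N\equiv4\pmod8$, although there are already three equivalence classes of order $20$. Our method does not decide whether the subfactors themselves are isomorphic.

\end{document}
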